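# Generic asymptotic stability of kinks in variable-coefficient scalar field equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every smooth double-well potential $F$ and generic exponentially decaying coefficients $b,c$ of any size, we determine the stability of every kink of $u_{tt}-u_{yy}-bu_y-cu+F'(u)=0$. If the linearized operator has no negative eigenvalue, the kink is asymptotically stable in the energy space, with no symmetry assumption. Otherwise it is unstable. The result covers the $\phi^4$ and sine-Gordon nonlinearities and proves a corrected form of a conjecture of Alammari and Snelson. The main new step shows that, for a fixed nonlinearity, the nonlinear Fermi golden rule holds generically at every order.

## 1. Introduction

We consider
$$u_{tt}-u_{yy}-b(y)u_y-c(y)u+F'(u)=0,\qquad y\in\mathbb R, \tag{1.1}$$
where $F\in C^\infty(\mathbb R)$ satisfies
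$$F(a_\pm)=F'(a_\pm)=0,\qquad F''(a_\pm)=m^2>0,\qquad F>0\text{ on }(a_-,a_+). \tag{1.2}$$
A variable coefficient in front of $u_{yy}$ can be removed by a change of variable, as in [AS].

A *kink* is a stationary solution $T$ with $T(\pm\infty)=a_\pm$. Its linearized operator is
$$\mathcal L=-\partial_y^2-b\partial_y-c+F''(T).$$
We write $S$ for the kink when $b=c=0$, and $S_\xi=S(\cdot-\xi)$. For a solution $u$, put
$$d_T(t)=\|u(t)-T\|_{H^1}+\|u_t(t)\|_{L^2}.$$

### Previous results

Alammari and Snelson [AS] studied existence, spectrum and orbital stability of kinks for small $b,c$. They gave a criterion for the threshold resonance of $-\partial_y^2+F''(S)$ to become an eigenvalue. They left asymptotic stability open. In particular, they proposed the variable-coefficient $\phi^4$ model without symmetry as a test case. For sine-Gordon, they asked whether the new eigenmode is damped, and conjectured asymptotic stability for a dense set of coefficients.

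For variable coefficients, Snelson [Sn] proved asymptotic stability of a $\phi^4$ kink under *odd* perturbations, with a small symmetric inhomogeneity. Moroni and Plaza [MP] decided Lyapunov stability for sine-Gordon with a point impurity. Acevedo and Muñoz [AM] proved conditional asymptotic stability of a particular unstable Yang–Mills kink.

For constant coefficients, asymptotic stability in the energy space is known in the following cases.

- For odd perturbations, it holds in the $\phi^4$ model [KMM1] and in other models with internal modes [KM, CM1].
- Without symmetry, it holds under a repulsivity condition that excludes internal modes and threshold resonances [KMMV].
- Without symmetry and with one internal mode, it holds under repulsivity and a second-order Fermi golden rule, by Chen, Li and Yang [CLY]. They verify these hypotheses for certain modifications of the $\phi^4$ and sine-Gordon potentials. They also report independent work of Kowalczyk and Martel on moving kinks with several internal modes.

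The criteria of [KMMV, CLY] do not cover the $\phi^4$ or sine-Gordon nonlinearities themselves. The constant-coefficient sine-Gordon kink is not asymptotically stable in the energy space, although it is in weighted spaces [CLL, CL].

### Results

Fix $\gamma>0$ and an integer $k\ge1$. Let $\mathcal X$ be the space of pairs $p=(b,c)\in C^k(\mathbb R;\mathbb R^2)$ such that $e^{\gamma|y|}p^{(j)}(y)\to0$ as $|y|\to\infty$ for $0\le j\le k$. With the weighted supremum norm it is a separable Banach space, in which $C_c^\infty$ is dense.

**Theorem 1.** *Let $F$ satisfy (1.2). There is a dense $G_\delta$ set $\mathcal G\subset\mathcal X$ such that, for every $(b,c)\in\mathcal G$ and every kink $T$, there are $\varepsilon_0,C>0$ with the following properties.*

*(a) If $d_T(t)\le\varepsilon_0$ for all $t\ge0$, then for every bounded interval $I$,*
$$\lim_{t\to\infty}\big(\|u(t)-T\|_{H^1(I)}+\|u_t(t)\|_{L^2(I)}\big)=0. \tag{1.3}$$

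*(b) If $\mathcal L$ has no negative eigenvalue, every solution with $d_T(0)\le\varepsilon_0/C$ is global and satisfies $d_T(t)\le Cd_T(0)$ and (1.3).*

*(c) If $\mathcal L$ has a negative eigenvalue, there are solutions with $d_T(0)$ arbitrarily small and $d_T(t)>\varepsilon_0$ for some $t>0$.*

The next theorem produces kinks of both types in the small-coefficient regime of [AS]. Define
$$\mathcal M_p(\xi)=\int(bS_\xi'+cS_\xi)S_\xi'\,dy .$$

**Theorem 2.** *Suppose $\mathcal M_{p_*}(\xi_*)=0\ne\mathcal M'_{p_*}(\xi_*)$. For small $\delta_0>0$, consider the open set*
$$\mathcal C=\{\delta p:\ 0<\delta<\delta_0,\ \|p-p_*\|_{\mathcal X}<\delta_0\}.$$
*For each $p\in\mathcal C$ there is a kink $T_p=S_{\xi_p}+O_{H^2}(\|p\|)$, with $\xi_p$ near $\xi_*$. The lowest eigenvalue of its linearized operator is*
$$\mathcal M_p'(\xi_p)/\|S'\|_{L^2}^2+O(\|p\|^2).$$
*For $p$ in an open dense subset of $\mathcal C$, this kink is asymptotically stable as in (b) if $\mathcal M'_{p_*}(\xi_*)>0$. It satisfies (a) and is unstable as in (c) if $\mathcal M'_{p_*}(\xi_*)<0$.*

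Both signs occur for every $F$, because $(S')^2$ and its derivative are linearly independent. For $\phi^4$ and sine-Gordon, with $S$ centered at $0$, the stable case holds for $p_*=(b,0)$ whenever $b\not\equiv0$ is odd and $yb(y)\ge0$.

To my knowledge these are the first asymptotic stability results for kinks of these two nonlinearities under arbitrary small energy-space perturbations. They hold whether or not the threshold resonance has become an eigenvalue. The set $\mathcal G$ contains an $L^1$-dense subset of the class of coefficients in [AS].

The hypotheses on $F,b,c$ are stronger than the $C^3$ and $L^1\cap L^\infty$ hypotheses of [AS]. Nothing is claimed for $b=c=0$.

**Why the conjecture needs correcting.** By (c), unstable kinks occur for a generic subset of an open set of small coefficients. The bound $d_T(t)\le C\varepsilon$ in the arXiv version of [AS, Theorem 1.3] cannot hold for them.

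Existence also needs more than is assumed in [AS, Theorem 1.1]. Take $c=0$ and $b=\delta b_1$, with $b_1>0$ and $\int b_1S'S''\ne0$. By first-order perturbation theory, $0$ is not an eigenvalue of $-\partial_y^2-b\partial_y+F''(S)$ for small $\delta>0$, as that theorem requires. But multiplying the stationary equation by $T'$ gives $\int b(T')^2=0$, so no kink exists. No result of [AS] is used below.

### Method and credit

Section 3 derives stability from four conditions. It combines the virial estimate of Kowalczyk, Martel and Muñoz [KMM2], the refined profiles of [CM1, CMS], and a Fermi golden rule functional as in [KM]. It also uses Cuccagna and Maeda's replacement of repulsivity by Kato smoothing [CM2], which builds on work of Mizumachi.

The main new point is that these conditions are generic. In Theorem 2 the lowest frequency is of size $\|p\|^{1/2}$. The Fermi golden rule is therefore needed at an order of size $\|p\|^{-1/2}$, which is unbounded. Bambusi and Cuccagna [BC] obtain such conditions by varying the nonlinearity, but here $F$ is fixed. We instead treat $b,c$ as controls for an ODE in $y$ and use Lie brackets, in the spirit of [SJ, So].

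## 2. Four conditions

We write $\langle f,g\rangle=\int fg$ and $\langle y\rangle=(1+y^2)^{1/2}$. A function is *localized* if it decays exponentially.

We use the following consequence of the comparison principle. Suppose $-f''+qf=g$ on a half-line, where $q$ has a positive limit, $g$ is localized and $f\to0$. Then $f,f',f''$ are localized there.

Let $\rho=\exp(\frac12\int_0^yb)$. Applying this fact to $\rho(T-a_\pm)$ shows that $T-S$, $T'$ and $T''$ are localized. Moreover
$$L:=\rho\mathcal L\rho^{-1}=-\partial_y^2+m^2+V,\qquad V=F''(T)-m^2-c+\tfrac12b'+\tfrac14b^2,$$
and $V$ is continuous and localized.

We recall some standard scattering theory [DT, §2]. The operator $L$ has finitely many eigenvalues, all simple and below $m^2$. For real $E$, take $\sqrt{E-m^2}\in[0,\infty)\cup i(0,\infty)$. The Jost solutions of $L\psi=E\psi$ satisfy $\psi_\pm\sim e^{\pm iy\sqrt{E-m^2}}$ at $\pm\infty$ and, uniformly in $E$,
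$$|\psi_\pm(y)|\le C\big(1+\max(\mp y,0)\big)\big|e^{\pm iy\sqrt{E-m^2}}\big|. \tag{2.1}$$
Their Wronskian $W(E)$ is jointly continuous in $E$ and $V\in L^1(\langle y\rangle dy)$. In addition:

- For $E<m^2$, $W(E)=0$ exactly at the eigenvalues.
- $W(m^2)=0$ exactly when $L\psi=m^2\psi$ has a nonzero bounded solution.
- For $E>m^2$, $|W(E)|\ge2\sqrt{E-m^2}$. All solutions and their derivatives are then bounded, and no nonzero solution tends to $0$ at either end.

Let $0<\omega_1<\dots<\omega_n<m$ be the square roots of the positive eigenvalues. Let $Y_j$ be corresponding real normalized eigenfunctions of $L$. We allow $n=0$, in which case all terms involving these modes are absent. The first three conditions are:

**(H1)** $0$ is not an eigenvalue of $L$.

**(H2)** $W(m^2)\ne0$.

**(H3)** $l_0m+l\cdot\omega\ne0$ for every nonzero $(l_0,l)\in\mathbb Z^{1+n}$ with $|l_0|m+\sum|l_j|\omega_j\le4m$.

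Order multi-indices componentwise, and let $e_j$ be the unit multi-indices. Put
$$\mathcal B=\{\beta\in\mathbb N_0^n:\beta\cdot\omega<m\},$$
and let $\mathcal R$ be the finite set of minimal elements of $\mathbb N_0^n\setminus\mathcal B$. Under (H3), every $\alpha\in\mathcal R$ satisfies $|\alpha|\ge2$ and $m<\alpha\cdot\omega<2m$. The set $\mathcal R$ contains a multiple of each $e_j$.

Put $u_0=T$ and $u_{e_j}=Y_j/\rho$. For $\beta\in\mathcal B\cup\mathcal R$ with $|\beta|\ge2$, define recursively
$$g_\beta=\text{the Taylor coefficient of }z^\beta\text{ in }F'\Big(\sum_{\beta'<\beta}u_{\beta'}z^{\beta'}\Big).$$
If $\beta\in\mathcal B$, also define
$$u_\beta=-\big(\mathcal L-(\beta\cdot\omega)^2\big)^{-1}g_\beta. \tag{2.2}$$
The inverse exists by (H3), and these functions are localized. The last condition is the Fermi golden rule.

**(H4)** For each $\alpha\in\mathcal R$, some solution of $L\psi=(\alpha\cdot\omega)^2\psi$ satisfies $\langle\psi,\rho g_\alpha\rangle\ne0$.

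**Proposition A.** *If a kink satisfies (H1)–(H4), then (a)–(c) of Theorem 1 hold for it.*

A *branch* is a smooth map $p\mapsto T_p\in S+H^2$, defined on an open set $\mathcal O\subset\mathcal X$, whose values are kinks satisfying (H1).

**Proposition B.** *On every branch, (H2)–(H4) hold on an open dense subset of $\mathcal O$.*

**Proof of Theorem 1 from the propositions.** The map
$$\mathcal F(T,p)=-T''-bT'-cT+F'(T)$$
is smooth from $(S+H^2)\times\mathcal X$ to $L^2$. Its derivative $\partial_T\mathcal F=\mathcal L$ is Fredholm of index $0$.

At a zero of $\mathcal F$, the full derivative is onto. Indeed, its range is closed, and any $f$ orthogonal to the range satisfies $\mathcal L^*f=0$ and, by varying $c$, $fT=0$. Thus $f$ solves a linear ODE and vanishes on an interval, so $f=0$.

We apply the parametric Sard–Smale theorem [Sm, U]. It says that if a smooth map between separable Banach spaces has $0$ as a regular value and is Fredholm in its first variable, then $0$ is a regular value of $\mathcal F(\cdot,p)$ for a residual set of $p$. For these $p$, every kink satisfies (H1).

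By the implicit function theorem, the set of pairs $(p,T)$ with $T$ a kink satisfying (H1) is covered by relatively open graphs of branches. By separability, countably many suffice. Remove from the residual set the nowhere dense exceptional set that Proposition B gives for each of these branches. What remains contains a dense $G_\delta$, and Proposition A applies to all its kinks. ∎

## 3. Proof of Proposition A

The function $v=\rho(u-T)$ solves
$$v_{tt}+Lv+N(v)=0,\qquad N(y,s)=\rho\,[F'(T+s/\rho)-F'(T)]-F''(T)s .$$
This equation is locally well posed in $H^1\times L^2$. For $|s|\le1$, all $s$-derivatives of $N$ are bounded and $N=O(s^2)$. The primitive $\mathcal N=\int_0^sN$ satisfies
$$|\mathcal N|\lesssim|s|^3,\qquad|\partial_y\mathcal N|\lesssim(|T'|+|b|)|s|^3.$$
The integral identities below are justified for energy-class solutions by mollification in $y$.

### 3.1. Two lemmas

For $z\in\mathbb C^n$ put
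$$\Lambda(z)=\sum_{\alpha\in\mathcal R}|z^\alpha|,\qquad G(z)=\sum_{\alpha\in\mathcal R}(z^\alpha+\bar z^\alpha)\rho g_\alpha .$$
If $d=\max_{\mathcal R}|\alpha|$, then $\Lambda(z)\gtrsim|z|^d$ for $|z|\le1$. Differentials in $z$ are taken in the real sense.

**Lemma 3.1.** *There are real-valued polynomials*
$$\Phi(z)=\sum_{\mu,\nu\in\mathcal B}z^\mu\bar z^\nu\phi_{\mu\nu}(y),\qquad \Omega_j(z)=\omega_j+\sum_{\nu\ne0}\Omega_{j\nu}z^\nu\bar z^\nu ,$$
*with $\phi_{00}=0$, $\phi_{e_j0}=\phi_{0e_j}=Y_j$, and all $\phi_{\mu\nu}$ localized together with two derivatives, such that the following holds. With $Z=(i\Omega_jz_j)_j$ and $\Psi=d\Phi\,Z$,*
$$d\Psi\,Z+L\Phi+N(\Phi)=G(z)+R(z), \tag{3.1}$$
*where, for small $z$, $|R|$ is at most $|z|\Lambda(z)$ times a fixed localized function.*

*Proof.* The $|z_j|$ are constant along $Z$, so
$$d\Psi\,Z=-\sum\big((\mu-\nu)\cdot\Omega\big)^2z^\mu\bar z^\nu\phi_{\mu\nu}.$$
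We make the coefficient of $z^\mu\bar z^\nu$ on the left of (3.1) vanish for all $\mu,\nu\in\mathcal B$, by induction on the degree $|\mu|+|\nu|$. This already holds in degrees $0$ and $1$.

If $\mu-\nu\notin\{\pm e_j\}$, the equation to solve is
$$\big(L-((\mu-\nu)\cdot\omega)^2\big)\phi_{\mu\nu}=H_{\mu\nu}.$$
Here $H_{\mu\nu}$ is real, localized and determined at lower degrees. Since $|(\mu-\nu)\cdot\omega|<m$, the operator is invertible by (H1) and (H3).

If $\mu-\nu=e_j$, the equation is
$$(L-\omega_j^2)\phi_{\mu\nu}=H_{\mu\nu}+2\omega_j\Omega_{j\nu}Y_j.$$
Choose $\Omega_{j\nu}\in\mathbb R$ to make the right side orthogonal to $Y_j$, and solve. The equations for $(\mu,\nu)$ and $(\nu,\mu)$ coincide, so we take $\phi_{\nu\mu}=\phi_{\mu\nu}$. Coefficients $\Omega_{j\nu}$ not determined in this way are set to zero.

For $\nu=0$ the recursion is (2.2). Hence $\phi_{\beta0}=\rho u_\beta$ for $\beta\neq0$, and for $\alpha\in\mathcal R$ the coefficients of $z^\alpha$ and $\bar z^\alpha$ equal $\rho g_\alpha$. Every other remaining monomial is a proper multiple of some $z^\alpha$ or $\bar z^\alpha$, so it is $O(|z|\Lambda)$. The Taylor remainder of $N$ beyond degree $d$ is $O(|\Phi|^{d+1})$ and also has the required bound. ∎

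**Lemma 3.2.** *Let $\sigma\in\mathbb R$. If $f\in H^1$ has compact support and $g=(L-\sigma^2)f\in L^1$, then, uniformly in $\sigma$ and $y$,*
$$\langle y\rangle^{-1}|f(y)|\lesssim\langle\sigma\rangle^{-1}\|g\|_{L^1}+\sum_j|\langle f,Y_j\rangle| .$$

*Proof.* Integration by parts and (2.1), with $E=\sigma^2$, give
$$|W(\sigma^2)f(y)|=\Big|\psi_+(y)\int_{-\infty}^y\psi_-g+\psi_-(y)\int_y^\infty\psi_+g\Big|\lesssim\langle y\rangle\|g\|_{L^1}.$$
By (H1) and (H2), $|W(\sigma^2)|\gtrsim\langle\sigma\rangle$ when $\sigma^2$ is outside small neighborhoods of the $\omega_j^2$. Near $\omega_j^2$, the operator $L-\sigma^2$ is uniformly invertible on $Y_j^\perp$, so
$$\|f\|_{H^1}\lesssim\|g\|_{H^{-1}}+|\langle f,Y_j\rangle|.$$
Now use $L^1\subset H^{-1}$ and $H^1\subset L^\infty$. ∎

### 3.2. Decomposition

Assume that $\varepsilon=\sup_{t\ge0}\|(v,v_t)\|_{H^1\times L^2}$ is small. The linear parts of $\Phi$ and $\Psi$ are $\sum(z_j+\bar z_j)Y_j$ and $\sum i\omega_j(z_j-\bar z_j)Y_j$. The inverse function theorem therefore gives a $C^1$ curve $z(t)$ such that
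$$v=\Phi(z)+\eta,\qquad v_t=\Psi(z)+\pi,\qquad\eta,\pi\perp Y_j,\qquad|z|+\|(\eta,\pi)\|_{H^1\times L^2}\lesssim\varepsilon .$$

Fix $\kappa\in(0,1)$ so that all localized functions above are $O(e^{-4\kappa|y|})$. Put
$$r=\dot z-Z(z),\qquad \ell(t)=\|e^{-2\kappa|y|}\eta\|_{L^2},\qquad Q=N(\Phi+\eta)-N(\Phi)-N(\eta).$$
Then $|Q|\lesssim\varepsilon e^{-4\kappa|y|}|\eta|$, and
$$\eta_t=\pi-d\Phi\,r,\qquad\pi_t=-L\eta-N(\eta)-Q-G-R-d\Psi\,r .$$
Pairing both equations with the $Y_j$ gives $|r|\lesssim\Lambda+\varepsilon\ell$. Since $|\alpha|\ge2$ for $\alpha\in\mathcal R$, it follows that
$$\tfrac d{dt}z^\alpha=i(\alpha\cdot\omega)z^\alpha+O\big(\varepsilon(\Lambda+\ell)\big),\qquad\alpha\in\mathcal R. \tag{3.2}$$

Let $P$ be the orthogonal projection onto $\{Y_1,\dots,Y_n\}^\perp$. Apply $P$ to the system and use $P\,d\Phi(0)=P\,d\Psi(0)=0$. This gives
$$\eta_t=\pi+f_1,\qquad\pi_t=-L\eta-N(\eta)-Q-PG+f_2, \tag{3.3}$$
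where $f_1=-P\,d\Phi\,r$ and $f_2=(1-P)(N(\eta)+Q)-PR-P\,d\Psi\,r$ satisfy
$$|f_1|+|\partial_yf_1|+|f_2|\lesssim\varepsilon(\Lambda+\ell)e^{-4\kappa|y|}.$$

### 3.3. Space-time estimates

Let $A\ge1/\kappa$ and $\tau\ge2$. Put $\zeta=\operatorname{sech}(y/A)$ and $w=\zeta\eta$. Write $\|\cdot\|_\tau$ for the norm of $L^2(0,\tau)$ in time, and define
$$M^2=\int_0^\tau\|w_y\|_{L^2}^2\,dt,\qquad K=\sup_y\frac{\|w(\cdot,y)\|_\tau}{\langle y\rangle},\qquad\Theta=\|\Lambda(z)\|_\tau,\qquad\mathcal E=M+K+\Theta .$$
These quantities are finite.

Constants $C$, and those implicit in $\lesssim$, do not depend on $A,\tau,\varepsilon$. Constants $C_A$ may depend on $A$. The symbol $\vartheta$ denotes any quantity of the form $CA^{-1/2}+C_A\varepsilon$.

Since $|\eta|\le e^{\kappa|y|}|w|$ and $w(y)=w(0)+\int_0^yw_y$,
$$\|\ell\|_\tau\lesssim K,\qquad\|w(\cdot,y)\|_\tau\le K+|y|^{1/2}M. \tag{3.4}$$
From $w(y)^2\le2w(0)^2+2|y|\,|\int_0^yw_y^2|$ and $\int_0^\infty s\operatorname{sech}^2s\,ds=\log2$, we also get
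$$\frac1{2A^2}\int\zeta^2w^2\le\frac2Aw(0)^2+(\log2)\|w_y\|_{L^2}^2. \tag{3.5}$$

**Step 1: local energy.** Let $E_{\rm loc}(t)=\int\zeta^4(\eta^2+\eta_y^2+\pi^2)$. By (3.3),
$$\frac d{dt}\int\zeta^4\eta\pi\ge\frac12\int\zeta^4\pi^2-C\Big(\int\zeta^4(\eta^2+\eta_y^2)+\Lambda^2+\ell^2\Big).$$
By (3.5), $\int\zeta^4(\eta^2+\eta_y^2)\le C_A(w(0)^2+\|w_y\|_{L^2}^2)$. Hence
$$\int_0^\tau E_{\rm loc}\,dt\le C_A(\varepsilon^2+\mathcal E^2). \tag{3.6}$$

**Step 2: virial estimate.** Let $\varphi=A\tanh(y/A)$, so that $\varphi'=\zeta^2$. Let $\Gamma=\varphi\partial_y+\frac12\varphi'$, which is antisymmetric. Using (3.3) and $(\log\zeta)''=-\zeta^2/A^2$, we find
$$\frac d{dt}\langle\pi,\Gamma\eta\rangle=-\|w_y\|_{L^2}^2+\frac1{2A^2}\int\zeta^2w^2-\langle V\eta+Q+PG-f_2,\Gamma\eta\rangle+\langle\pi,\Gamma f_1\rangle-\langle N(\eta),\Gamma\eta\rangle .$$
Integrate over $(0,\tau)$. The left side contributes $O(A\varepsilon^2)$. By (3.5), the first two terms on the right contribute at most $-(1-\log2)M^2+2K^2$.

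Since $|\Gamma\eta|\lesssim\langle y\rangle e^{\kappa|y|}(|w_y|+|w|)$, the third term contributes $O((K+\Theta)(M+K))$. The fourth is $O(\varepsilon(\Lambda+\ell)E_{\rm loc}^{1/2})$. By (3.6) it contributes at most $C_A\varepsilon(\varepsilon^2+\mathcal E^2)$.

For the last term, integration by parts gives
$$\langle N(\eta),\Gamma\eta\rangle=\int\zeta^2\big(\tfrac12\eta N(\eta)-\mathcal N(\eta)\big)-\int\varphi\,(\partial_y\mathcal N)(y,\eta).$$
The second integral contributes $O(\varepsilon K^2)$. The first is $O(B)$, where
$$B:=\int\zeta^2|\eta|^3=\int\cosh(y/A)|w|^3\le3A\int\cosh(y/A)\,w^2|w_y|\le3A\|\eta\|_{L^\infty}^{1/2}B^{1/2}\|w_y\|_{L^2}.$$
Thus $B\lesssim A^2\varepsilon\|w_y\|_{L^2}^2$. Altogether,
$$M^2\le C(K^2+\Theta^2)+C_A\varepsilon^2+\vartheta\mathcal E^2. \tag{3.7}$$

**Step 3: localization.** Let $\chi(y)=\chi_0(y/A)$, where $\chi_0\in C_c^\infty(-2,2)$ takes values in $[0,1]$ and equals $1$ on $[-1,1]$. Then $(\tilde\eta,\tilde\pi)=\chi(\eta,\pi)$ solves
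$$\tilde\eta_t=\tilde\pi+\tilde f_1,\qquad\tilde\pi_t=-L\tilde\eta-PG+\tilde f_2, \tag{3.8}$$
with
$$\tilde f_1=\chi f_1,\qquad\tilde f_2=-2\chi'\eta_y-\chi''\eta+(1-\chi)PG+\chi\big(f_2-N(\eta)-Q\big).$$
Define $\|f\|_*=\int\|f(\cdot,y)\|_\tau\,dy$.

The commutator $2\chi'\eta_y+\chi''\eta$ is supported in $|y|\le2A$ and is $O(A^{-1}|w_y|+A^{-2}|w|)$. By Cauchy–Schwarz and (3.4), its norm is $O(A^{-1/2}\mathcal E)$. The term $(1-\chi)PG$ has norm $O(e^{-\kappa A}\Theta)$. Each remaining term has norm at most $C_A\varepsilon\mathcal E$. Hence
$$\|\tilde f_1\|_*+\|\tilde f_2\|_*\le\vartheta\mathcal E. \tag{3.9}$$

**Step 4: damping of the internal modes.** Fix $\alpha\in\mathcal R$ and put $\lambda=\alpha\cdot\omega$. By (H4) there is a real bounded $\psi$ with $L\psi=\lambda^2\psi$ and $\langle\psi,\rho g_\alpha\rangle=1$. It is orthogonal to every $Y_j$.

Let $a(t)=\langle\psi,\tilde\pi+i\lambda\tilde\eta\rangle$, so that $|a|\le C_AE_{\rm loc}^{1/2}\le C_A\varepsilon$. By (3.2) and (3.8),
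$$\frac d{dt}(\bar z^\alpha a)=-\bar z^\alpha\sum_{\beta\in\mathcal R}(z^\beta+\bar z^\beta)\langle\psi,\rho g_\beta\rangle+\bar z^\alpha\langle\psi,\tilde f_2+i\lambda\tilde f_1\rangle+O\big(\varepsilon(\Lambda+\ell)|a|\big).$$
The sum contains the term $-|z^\alpha|^2$. Each of its other products, $\bar z^\alpha z^\beta$ or $\bar z^\alpha\bar z^\beta$, has nonzero frequency by (H3). By (3.2), such a product equals a constant times its own time derivative, up to $O(\varepsilon\Lambda(\Lambda+\ell))$. Its integral is therefore $O(\varepsilon^2+\varepsilon\mathcal E^2)$.

Integrate, use (3.6) and (3.9), and sum over $\alpha$. We obtain
$$\Theta^2\le C_A\varepsilon^2+\vartheta\mathcal E^2. \tag{3.10}$$

**Step 5: smoothing.** Let $\theta(t)=\min(1,t,\tau-t)$ on $[0,\tau]$ and $\theta=0$ elsewhere. Put
$$q_1=\theta\tilde f_1+\theta'\tilde\eta,\qquad q_2=\theta(\tilde f_2-PG)+\theta'\tilde\pi.$$
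Then $\|q_1\|_*+\|q_2\|_*\le C\Theta+\vartheta\mathcal E+C_A\varepsilon$. Multiplying (3.8) by $\theta$ and taking the Fourier transform in time gives
$$(L-\sigma^2)\widehat{\theta\tilde\eta}=\hat q_2+i\sigma\hat q_1 .$$
Lemma 3.2, Minkowski's inequality and Plancherel's theorem yield
$$\langle y\rangle^{-1}\|\theta\tilde\eta(\cdot,y)\|_\tau\lesssim\|q_1\|_*+\|q_2\|_*+\sum_j\|\langle\tilde\eta,Y_j\rangle\|_\tau .$$
Here $|\langle\tilde\eta,Y_j\rangle|=|\langle(1-\chi)\eta,Y_j\rangle|\lesssim e^{-\kappa A}\ell$. Also $\|(1-\theta)\tilde\eta(\cdot,y)\|_\tau\lesssim\varepsilon$.

For $|y|\le A$ we have $|w|\le|\tilde\eta|$. For $|y|>A$, (3.4) gives $\langle y\rangle^{-1}\|w(\cdot,y)\|_\tau\le A^{-1/2}\mathcal E$. Therefore
$$K\le C\Theta+\vartheta\mathcal E+C_A\varepsilon. \tag{3.11}$$

### 3.4. Conclusion

Estimates (3.10), (3.11) and (3.7) give
$$\mathcal E^2\le C_A\varepsilon^2+(CA^{-1/2}+C_A\varepsilon)\mathcal E^2 .$$
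Choose $A$ large, and then require $\varepsilon$ to be small. It follows that $\mathcal E\le C_A\varepsilon$, uniformly in $\tau$. By (3.6),
$$\int_0^\infty\big(E_{\rm loc}(t)+|z(t)|^{2d}\big)\,dt\le C_A\varepsilon^2 .$$
The curve $z$ is Lipschitz. So is $E_{\rm loc}$, by (3.3) and one integration by parts. Hence both tend to zero, which proves (a).

The energy
$$H=\tfrac12\|v_t\|_{L^2}^2+\tfrac12\langle Lv,v\rangle+\int\mathcal N(y,v)$$
is conserved. Let $P_-$ be the finite-rank projection onto the negative eigenspaces of $L$. By (H1), there is $c_0>0$ such that, for small $(v,v_t)$,
$$c_0\|(v,v_t)\|_{H^1\times L^2}^2-C\|P_-v\|_{L^2}^2\le H\le C\|(v,v_t)\|_{H^1\times L^2}^2. \tag{3.12}$$
If $P_-=0$, a continuity argument gives global existence and $d_T(t)\le Cd_T(0)$. Together with (a), this proves (b).

Otherwise, let $Y$ be an eigenfunction with negative eigenvalue. The data $(sY,0)$ have $H<0$ for small $s\ne0$. Suppose the solution kept $d_T\le\varepsilon_0$. It would then exist for all $t\geq0$, and (a) would give $P_-v(t)\to0$. By (3.12) we would get $H\ge0$, a contradiction. This proves (c). ∎

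## 4. Proof of Proposition B: the linear conditions

### Smooth dependence

Let $H^2_\kappa$ and $L^2_\kappa$ be the spaces of $f$ with $\cosh(\kappa y)f$ in $H^2$ and $L^2$, respectively. Conjugation by $\cosh(\kappa y)$ changes $\mathcal L$ by $O(\kappa)$ as an operator from $H^2$ to $L^2$. So invertibility of $\mathcal L-E$ persists in the weighted spaces for small $\kappa>0$.

At a simple eigenvalue $E$ with localized eigenfunction $f_0$, the same holds for the invertible map
$$(f,\mu)\mapsto\big((\mathcal L-E)f-\mu f_0,\ \langle f_0,f\rangle\big).$$

The implicit function theorem now gives the following near any point of a branch, for sufficiently small $\kappa$. The functions $T_p-S\in H^2_\kappa$ and $V\in L^2_\kappa\cap L^\infty$ are smooth in $p$. Each eigenvalue continues smoothly, as does its eigenfunction in $H^2_\kappa$.

By continuity of $W$, condition (H2) is open. Near a point where it holds, no eigenvalue approaches $m^2$, so $n$ is constant and $\omega$ is smooth. There, (H3) fails on a locally finite union of closed sets, so (H3) is open too.

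Where (H2) and (H3) both hold, $\mathcal B$ and $\mathcal R$ are locally constant. The functions $u_\beta\in H^2_\kappa$ (for $\beta\ne0$) and $g_\beta\in L^2_\kappa$ are then locally smooth in $p$.

### A distinguished interval

Put
$$h(s)=sF''(s)-F'(s).$$
The stationary equation gives $\mathcal LT=h(T)$.

The function $h$ is not affine on $(a_-,a_+)$. If it were, $h'(s)=sF'''(s)$ would be constant. Since $F''(a_-)=F''(a_+)$, Rolle's theorem would make this constant zero. Then $F''\equiv m^2$ on the interval, contradicting $F'(a_-)=F'(a_+)$.

Fix an open interval $J\subset(a_-,a_+)\setminus\{0\}$ on which $h''\ne0$. A kink takes every value in $J$. So it has an interval $I=[y_0,y_1]$, with $y_0<y_1$, such that
$$T(I)\subset J,\qquad T'\ne0\text{ on }I. \tag{4.1}$$

### Density of (H2) and (H3)

Let $q\in C_c^\infty$ be supported in an open interval where $T\ne0$. The coefficients $(b+sq,\ c-sqT'/T)$ have the same kink $T$, which lies on the branch for small $s$ by local uniqueness. Writing a dot for $\partial_s|_{s=0}$, and $U=\rho T$, we have
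$$\dot V=\frac{qT'}T+\frac{q'}2+\frac{bq}2=\frac{(U^2q)'}{2U^2}.$$
Consequently, if a continuous $f$ satisfies $\int\dot Vf=0$ for all such $q$, then $f$ is a constant multiple of $U^2$ on that interval.

Suppose (H2) fails, and let $\psi\ne0$ be a real bounded solution of $L\psi=m^2\psi$. Green's identity gives $\dot W(m^2)=\pm\int\dot V\psi_+\psi_-$, which is a nonzero multiple of $\int\dot V\psi^2$. If this vanished for all $q$ supported in the interior of $I$, then $\psi$ would be a nonzero multiple of $U$ there. This would give $h(T)=\mathcal LT=m^2T$ on $I$, contradicting (4.1). So (H2) is dense.

Where (H2) holds, for $l\in\mathbb Z^n\setminus\{0\}$ we have
$$l\cdot\dot\omega=\int\dot Vf,\qquad f=\sum_j\frac{l_j}{2\omega_j}Y_j^2 .$$
At least one of $a_\pm$ is nonzero, so $U$ is bounded away from zero on some half-line. On that half-line $f\to0$. Also $f\not\equiv0$ there, because the $Y_j$ have distinct exact exponential decay rates. Thus $f$ is not a multiple of $U^2$, and $l\cdot\omega$ has nonzero differential. Each relation excluded by (H3) therefore defines a nowhere dense set, and (H3) is dense.

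## 5. Proof of Proposition B: the Fermi golden rule

We work near a point where (H1)–(H3) hold. Fix $\alpha\in\mathcal R$ and put $\lambda=\alpha\cdot\omega$. It suffices to show that the set where (H4) fails for this $\alpha$ is closed and has empty interior.

### 5.1. Reduction to an ODE

The map $\mathcal L-\lambda^2:H^2_\kappa\to L^2_\kappa$ is injective. Its range consists exactly of those $g$ with $\langle\psi,\rho g\rangle=0$ for all solutions of $L\psi=\lambda^2\psi$.

Necessity follows by integration by parts. Conversely, for such $g$, the variation-of-constants solutions starting from $-\infty$ and from $+\infty$ coincide. Their kernel and its $y$-derivative are bounded, so Young's inequality puts this solution in $H^2_\kappa$.

The range thus has codimension two, and there is a bounded left inverse $B_0$ at the base point. Nearby,
$$B_p=\big[B_0(\mathcal L_p-\lambda_p^2)\big]^{-1}B_0$$
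is a smooth family of left inverses. Condition (H4) fails for $\alpha$ exactly when $(\mathcal L_p-\lambda_p^2)B_pg_\alpha=g_\alpha$. This is a closed condition.

**Suppose that (H4) fails for $\alpha$ on a nonempty open set $\mathcal U$.** On $\mathcal U$, the function $u_\alpha=-B_pg_\alpha\in H^2_\kappa$ is smooth in $p$ and solves $(\mathcal L-\lambda^2)u_\alpha=-g_\alpha$.

Let $\mathcal A$ be the finite-dimensional algebra of real polynomials in $z_1,\dots,z_n$, modulo all monomials $z^\beta$ with $\beta\not\le\alpha$. For $f\in C^\infty(\mathbb R)$ and $\mathbf a\in\mathcal A$ with constant term $a_0$, define
$$f(\mathbf a)=\sum_{j\le|\alpha|}\frac{f^{(j)}(a_0)}{j!}(\mathbf a-a_0)^j .$$
The differential of $\mathbf a\mapsto f(\mathbf a)$ is multiplication by $f'(\mathbf a)$. Define a linear map $D$ on $\mathcal A$ by $Dz^\beta=(\beta\cdot\omega)z^\beta$.

By the construction of the $u_\beta$, the function $\mathbf u(y)=\sum_{\beta\le\alpha}u_\beta(y)z^\beta$ satisfies
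$$\mathbf u''+b\mathbf u'+c\mathbf u+D^2\mathbf u-F'(\mathbf u)=0 \tag{5.1}$$
for every $p\in\mathcal U$. The corresponding linearized operator is
$$\mathbf L=-\partial_y^2-b\partial_y-c-D^2+F''(\mathbf u).$$

### 5.2. A convenient point of $\mathcal U$

We can choose $(b,c)\in\mathcal U$ and $I$ satisfying (4.1) so that
$$f_0,f_1,f_2\in C^{k+1}(I),\quad f_0=bf_1+cf_2\quad\Longrightarrow\quad f_0=f_1=f_2=0. \tag{5.2}$$

To see this, start from a smooth pair in $\mathcal U$ and fix $I$. Property (4.1) persists under small changes of $p$. Choose disjoint dense sequences $(s_i)$ and $(t_i)$ in the interior of $I$. Add to $b$ and $c$, respectively, small nonzero multiples of
$$\sum_i2^{-i}(y-s_i)_+^{k+1},\qquad\sum_i2^{-i}(y-t_i)_+^{k+1},$$
each multiplied by a smooth cutoff equal to $1$ near $I$. In the interior of $I$, the function $b^{(k)}$ then fails to be differentiable exactly at the $s_i$, and $c^{(k)}$ exactly at the $t_i$.

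If $f_0=bf_1+cf_2$, differentiating $k$ times shows that $b^{(k)}f_1+c^{(k)}f_2\in C^1$. This forces $f_1(s_i)=0$ and $f_2(t_i)=0$ for all $i$, which proves (5.2). We fix this pair $(b,c)$ from now on.

### 5.3. Controllability

**Lemma 5.1.** *Let $J'$ be an open interval not containing $0$. Let $\mathcal H\subset C^\infty(J')$ be a finite-dimensional space that contains the function $s$ and is closed under $(f,g)\mapsto(fg)'$. Then every element of $\mathcal H$ is affine.*

*Proof.* Replacing $f(s)$ by $-f(-s)$ if necessary, assume $J'\subset(0,\infty)$, and complexify $\mathcal H$.

Since $(sf)'=f+sf'$, the operator $s\,d/ds$ preserves $\mathcal H$. So $\mathcal H$ is spanned by generalized eigenvectors $f=s^\mu q(\log s)$, with $q$ a nonzero polynomial. Call $\mu$ the exponent of $f$. Only finitely many exponents can occur in $\mathcal H$.

If $\mu=1$, the operation $f\mapsto(f^2)'$ preserves the exponent and doubles $\deg q$. Hence $q$ is constant.

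If $\mu\ne1$, the nonzero iterates of this operation have the distinct exponents $1+2^j(\mu-1)$. So some iterate vanishes, and the last nonzero iterate is constant. Then $1\in\mathcal H$, so $\mathcal H$ is closed under differentiation. The nonzero derivatives of $f$ have distinct exponents, so $f$ is a polynomial.

Thus $\mathcal H$ consists of polynomials. If their maximal degree $j$ were at least $2$, then $(f^2)'$ would have degree $2j-1>j$ for some $f\in\mathcal H$. ∎

**Lemma 5.2.** *There are $\dot b,\dot c\in C_c^\infty(y_0,y_1)$ such that the solution of*
$$\mathbf L\mathbf w=\dot b\,\mathbf u'+\dot c\,\mathbf u,\qquad\mathbf w=0\text{ for }y\le y_0, \tag{5.3}$$
*satisfies $(\mathbf w,\mathbf w')(y_1)=(0,z^\alpha)$.*

*Proof.* On $\mathcal A^2$, with coordinates $(\mathbf a,\mathbf v)$, define the vector fields
$$X_0=(\mathbf v,\ F'(\mathbf a)-D^2\mathbf a),\qquad X_1=(0,\mathbf v),\qquad X_2=(0,\mathbf a).$$
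By (5.1), $\mathbf x=(\mathbf u,\mathbf u')$ solves $\mathbf x'=(X_0-bX_1-cX_2)(\mathbf x)$. Equation (5.3) is the linearization of this system, with source $-\dot bX_1-\dot cX_2$.

The attainable values of $(\mathbf w,\mathbf w')(y_1)$ form a linear subspace of $\mathcal A^2$. Let $\Xi(y_1)$ be any covector annihilating it. We must show that $\Xi(y_1)\cdot(0,z^\alpha)=0$.

Extend $\Xi$ to $I$ by the adjoint equation
$$\Xi'=-\Xi\,(dX_0-b\,dX_1-c\,dX_2)(\mathbf x).$$
Both $\mathbf x$ and $\Xi$ are $C^{k+1}$. Let $\mathfrak s$ be the space of smooth vector fields $X$ with $\Xi\cdot X(\mathbf x)\equiv0$ on $I$. For all $\dot b,\dot c$,
$$0=\Xi(y_1)\cdot(\mathbf w,\mathbf w')(y_1)=-\int_I\Xi\cdot(\dot bX_1+\dot cX_2)(\mathbf x)\,dy,$$
so $X_1,X_2\in\mathfrak s$.

*Brackets.* Write $[X,Y]=dY\,X-dX\,Y$. For $X\in\mathfrak s$, differentiation in $y$ gives
$$\Xi\cdot[X_0,X](\mathbf x)=b\;\Xi\cdot[X_1,X](\mathbf x)+c\;\Xi\cdot[X_2,X](\mathbf x).$$
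By (5.2), $[X_i,X]\in\mathfrak s$ for $i=0,1,2$. Direct calculation gives
$$[X_1,X_0]=(\mathbf v,\ -F'(\mathbf a)+D^2\mathbf a),\qquad[X_1,[X_1,X_0]]=X_0 .$$
Thus $X_0\in\mathfrak s$. Hence $\mathfrak s$ contains the whole Lie algebra $\mathfrak g$ generated by $X_0,X_1,X_2$.

For a smooth map $f:\mathcal A\to\mathcal A$, write $\hat f=(0,f(\mathbf a))$. Adding and subtracting $X_0$ and $[X_1,X_0]$ shows that $\mathfrak g$ contains $X_3=(\mathbf v,0)$ and $(0,F'(\mathbf a)-D^2\mathbf a)$. Moreover,
$$[\hat f,[\hat g,X_3]]=-(0,\ df\,g+dg\,f). \tag{5.4}$$
Take $f(\mathbf a)=\mathbf a$ and $g(\mathbf a)=F'(\mathbf a)-D^2\mathbf a$. Then
$$df\,g+dg\,f-2g=\mathbf aF''(\mathbf a)-F'(\mathbf a)=h(\mathbf a).$$
So the space
$$\mathcal H=\{f\in C^\infty(\mathbb R):\hat f\in\mathfrak g\}$$
contains $s$ and $h$. By (5.4) it is closed under $(f,g)\mapsto(fg)'$. By Lemma 5.1, its restriction to any open subinterval of $J$ is infinite-dimensional.

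*Conclusion.* Every $f\in\mathcal H$ satisfies, on $I$,
$$\sum_{j=0}^{|\alpha|}K_j(y)f^{(j)}(T(y))=0,\qquad K_j=\frac1{j!}\,\Xi\cdot\big(0,(\mathbf u-T)^j\big). \tag{5.5}$$
The only monomial of degree at least $|\alpha|$ that survives in $\mathcal A$ is $z^\alpha$. Hence
$$K_{|\alpha|}=\frac1{\alpha!}\Big(\prod_ju_{e_j}^{\alpha_j}\Big)\;\Xi\cdot(0,z^\alpha).$$

Suppose $\Xi\cdot(0,z^\alpha)\not\equiv0$ on $I$. Eigenfunctions have isolated zeros, so $K_{|\alpha|}\ne0$ on some open subinterval. By (4.1), $T$ maps it diffeomorphically onto a subinterval of $J$. There (5.5) is a nonsingular linear ODE satisfied by every $f\in\mathcal H$. This contradicts infinite-dimensionality. Hence $\Xi\cdot(0,z^\alpha)\equiv0$, as required. ∎

### 5.4. The contradiction

Take $\dot b,\dot c,\mathbf w$ from Lemma 5.2. Since $F''(\mathbf u)z^\alpha=F''(T)z^\alpha$, uniqueness for ODEs gives $\mathbf w=f(y)z^\alpha$ for $y\ge y_1$, where $f\ne0$ solves $\mathcal Lf=\lambda^2f$.

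Equation (5.1) holds throughout $\mathcal U$, so we may differentiate it in the direction $(\dot b,\dot c)$. Subtracting (5.3), we find that $\mathbf d=\dot{\mathbf u}-\mathbf w$ solves
$$\mathbf L\mathbf d=2D\dot D\mathbf u .$$
All components of $\dot{\mathbf u}$ lie in $H^2$. Therefore
$$d_\beta\in H^2\ \text{ for }\beta<\alpha,\qquad d_\alpha\to0\text{ at }-\infty,\qquad d_\alpha\not\to0\text{ at }+\infty. \tag{5.6}$$

The constant component of the equation is $\mathcal Ld_0=0$, so $d_0=0$ by (H1). For $e_j\le\alpha$, the $z_j$-component is then
$$(\mathcal L-\omega_j^2)d_{e_j}=2\omega_j\dot\omega_ju_{e_j}.$$
Pairing with $\rho^2u_{e_j}$ gives $\dot\omega_j=0$. Hence $d_{e_j}=\tau_ju_{e_j}$ for some constants $\tau_j$. It follows that $\dot D=0$ on $\mathcal A$, and so $\mathbf L\mathbf d=0$.

The derivations $z_j\partial_{z_j}$ of $\mathcal A$ commute with $D$. Applying them to (5.1) gives $\mathbf L(z_j\partial_{z_j}\mathbf u)=0$. Subtract $\sum_j\tau_jz_j\partial_{z_j}\mathbf u$ from $\mathbf d$. This preserves both $\mathbf L\mathbf d=0$ and (5.6), and it makes the components of degree $0$ and $1$ vanish.

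Now argue by induction on $|\beta|$. Once the lower components vanish,
$$\big(\mathcal L-(\beta\cdot\omega)^2\big)d_\beta=0.$$
For $\beta<\alpha$ with $|\beta|\ge2$, (H3) gives $d_\beta=0$. Finally, $\mathcal Ld_\alpha=\lambda^2d_\alpha$ with $\lambda>m$, and $d_\alpha\to0$ at $-\infty$. So $d_\alpha=0$, contradicting (5.6).

Thus no such open set $\mathcal U$ exists. This proves Proposition B and completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

We use a standard Lyapunov–Schmidt reduction. The operator $-\partial_y^2+F''(S_\xi)$ has the simple isolated lowest eigenvalue $0$, with eigenfunction $S_\xi'>0$. For $(\xi,p)$ near $(\xi_*,0)$, the implicit function theorem gives smooth $v(\xi,p)\in H^2$ and $\mu(\xi,p)\in\mathbb R$, both vanishing at $p=0$, such that
$$\mathcal F(S_\xi+v,p)=\mu S_\xi',\qquad\langle v,S_\xi'\rangle=0. \tag{6.1}$$
Pairing with $S_\xi'$ gives
$$\|S'\|_{L^2}^2\,\mu=-\mathcal M_p(\xi)+O(\|p\|^2).$$
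By smoothness, this expansion may be differentiated in $\xi$.

If $\delta_0$ is small and $p\in\mathcal C$, then $\mu(\cdot,p)$ has a unique zero $\xi_p$ near $\xi_*$. This zero is simple, hence smooth in $p$. So $T_p=S_{\xi_p}+v(\xi_p,p)$ is a smooth family of kinks.

Differentiating (6.1) in $\xi$ at $\xi_p$ gives
$$\mathcal L(S_\xi'-\partial_\xi v)=-(\partial_\xi\mu)S_\xi',\qquad\|\partial_\xi v\|_{H^2}=O(\|p\|).$$
Thus $\rho(S_\xi'-\partial_\xi v)$ is an approximate eigenfunction of the self-adjoint operator $L$, with error $O(\|p\|^2)$. Hence $L$ has a spectral point
$$\mathcal M_p'(\xi_p)/\|S'\|_{L^2}^2+O(\|p\|^2).$$
For $p\in\mathcal C$ this number is nonzero and has the sign of $\mathcal M'_{p_*}(\xi_*)$.

The operator $L$ differs from $-\partial_y^2+F''(S_{\xi_p})$ by a bounded potential of size $O(\|p\|)$. So this point is its lowest eigenvalue, and the rest of its spectrum is positive. In particular (H1) holds, and $p\mapsto T_p$ is a branch on $\mathcal C$. Propositions A and B complete the proof. ∎
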